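\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\dett}{\mathrm{det}}
\newcommand{\GB}{\mathrm{GB}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\fl}[1]{\|#1\|_{\mathrm{fl}}}
\newcommand{\eps}{\varepsilon}

\title[Curvature hyperdeterminants]{Curvature hyperdeterminants and the Hopf sign conjecture under pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
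In the 1930s, Hopf asked whether the sign of the sectional curvature of a closed manifold of even dimension $n$ determines the sign of its Euler characteristic. In negative curvature, the known pinching theorems require the curvature to be constant up to a relative error $O(1/n)$. We prove the conjecture when the relative error at each point is at most $cn^{-1/6}$, for an absolute constant $c>0$. We treat the Gauss--Bonnet integrand as a hyperdeterminant, bring the curvature tensor to a normal form, and show that the remaining signed sum cannot vanish. We also determine, up to an exponential factor, the largest value of the integrand under a two-sided curvature bound, and prove the positivity of Chern forms of pinched Griffiths positive bundles.
\end{abstract}
\maketitle

\section{Introduction}

Let $n=2m$, and let $R$ be an algebraic curvature tensor on $\mathbb{R}^n$, with sectional curvature $R(x,y,x,y)$ on orthonormal pairs $x,y$. Its \textit{Gauss--Bonnet integrand} is
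\begin{equation}\label{eq:gb}
\GB(R):=\frac{1}{2^m n!}\sum_{\sigma,\tau\in S_n}\sgn(\sigma)\sgn(\tau)\prod_{i=1}^m R_{\sigma(2i-1),\sigma(2i),\tau(2i-1),\tau(2i)}.
\end{equation}
It equals $1$ on the curvature tensor of the unit sphere $S^n$, whose volume we denote by $v_n$.

\begin{theorem}[Chern \cite{chern44}]\label{th:chern}
For every closed Riemannian manifold $M$ of even dimension $n$,
$$\chi(M)=\frac{2}{v_n}\int_M \GB(R)\,d\!\vol.$$
\end{theorem}

In negative sectional curvature, the \textit{Hopf sign conjecture} predicts that $(-1)^m\chi(M)>0$ (see \cite[Ch.~11]{luck} for a survey). It holds for $n\le4$, where the integrand has the expected sign \cite{chern55}, and for K\"ahler manifolds \cite{gromov}. For $n\ge6$ the integrand can have the wrong sign \cite{geroch,klembeck}, so one asks how much pinching is enough. Say that the curvature is \textit{$(1-\eps)$-pinched} if it has one sign and varies by at most a factor $1-\eps$. Arbitrarily pinched manifolds need not carry a hyperbolic metric \cite{gt}, so the question does not reduce to constant curvature.

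Two methods are known. First, $\GB(R)>0$ when the curvature operator is positive definite \cite{kulkarni}, and Bourguignon and Karcher \cite{bk} found a pinching, with $\eps$ of order $1/n$, that guarantees this. Second, one can prove the vanishing of $L^2$-harmonic forms outside the middle degree. This was done by Donnelly and Xavier \cite{dx} and refined in \cite{jx,bb}. It gives the conjecture for global pinching $(1-1/m)^2$, where $\eps<4/n$. We know of no earlier result for general manifolds that goes beyond the order $1/n$.

The sum \eqref{eq:gb} is a Pfaffian-type version of Cayley's \textit{combinatorial hyperdeterminant} \cite{cay} of a $4$-way tensor,
$$
\dett_4(X):=\frac1{n!}\sum_{\sigma_1,\ldots,\sigma_4\in S_n}\sgn(\sigma_1\sigma_2\sigma_3\sigma_4)\prod_{i=1}^nX_{\sigma_1(i),\ldots,\sigma_4(i)}.
$$
Amanov \cite{amanov} recently proved that hyperdeterminants of semisimple algebra tensors are nonzero. He first uses relative invariance to put the tensor in a normal form. He then recognizes the remaining signed sum as the identity coefficient of a power of a Young symmetrizer $c$, which is nonzero because of the quadratic relation $c^2=hc$. Our argument for curvature tensors, where no closed formula is available, has a similar outline. Our normal form is an Einstein tensor, the signed sum becomes a constant term in an exterior algebra, and the estimates rest on a quadratic inequality between operator norms.

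\begin{theorem}[Main theorem]\label{th:main}
Let $n=2m\ge4$ and $0\le\eps\le10^{-7}n^{-1/6}$.
\begin{enumerate}
\item[(i)] If all sectional curvatures of an algebraic curvature tensor $R$ on $\mathbb{R}^n$ lie in $[1-\eps,1]$, then $\GB(R)\ge\frac12(1+5\eps)^{-m}$.
\item[(ii)] Let $M$ be a closed Riemannian $n$-manifold with $-\kappa\le\sec\le-(1-\eps)\kappa$ for a continuous function $\kappa>0$. Then
$$(-1)^m\chi(M)\ge\frac{(1+5\eps)^{-m}}{v_n}\int_M\kappa^m\,d\!\vol>0.$$
\end{enumerate}
\end{theorem}

This does not settle the Hopf conjecture in full, and we do not obtain a pinching constant independent of $n$. The gain is in the order of $\eps$, from $n^{-1}$ to $n^{-1/6}$. We have not optimized the constant; as it stands, our bound exceeds $4/n$ for $n\ge10^{10}$. The next example shows that the new range cannot be reached through the curvature operator.

\begin{example}[An indefinite curvature operator]
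Let $R^0$ be the curvature tensor of $S^n$. Let $R^1$ be that of $\mathbb{CP}^m$, with $1\le\sec\le4$; its curvature operator has the eigenvalue $n+2$ on the K\"ahler form. The sectional curvatures of $R^0-\frac\eps4R^1$ lie in $[1-\eps,1]$, but its curvature operator has a negative eigenvalue as soon as $\eps>4/(n+2)$.
\end{example}

The proof has two parts. We first bound the operators that a $4$-way tensor defines on an exterior algebra. We then use these bounds to show that a certain constant term is nonzero.

\subsection{The size of the hyperdeterminant}
Splitting the four modes of a tensor $X$ into two nonempty groups turns it into a matrix. Let $\fl{X}$ be the largest operator norm of these \textit{flattenings}. The first part of the proof already gives the following.

\begin{theorem}\label{th:size}
For $X\in(\mathbb{C}^n)^{\otimes4}$ we have $|\dett_4(X)|\le(100\fl{X})^n$. If $n=2m$ and an algebraic curvature tensor $R$ satisfies $|\sec|\le\kappa$, then
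$$|\GB(R)|\le(90\kappa)^m.$$
Consequently, a closed $n$-manifold with $|\sec|\le1$ satisfies $|\chi(M)|\le2\cdot90^m\vol(M)/v_n$. If also $\Ric\ge(n-1)\delta>0$, then $|\chi(M)|\le2(90/\delta)^m$.
\end{theorem}

The first three inequalities are sharp up to the constants $100$ and $90$. For the second and third, take the sphere. For the first, take the matrix multiplication tensor $\tr(A_1A_2A_3A_4)$ of $N\times N$ matrices. Here $n=N^2$, the flattening norm is $N$, and by \cite{amanov} the hyperdeterminant has modulus $\prod_{i<N}(N+i)!/i!\ge(N/e)^n$. For $\delta\le\sec\le1$, Berger \cite{berger} proved $|\chi(M)|\le2^{-m}(2m)!\,\delta^{-m}$; the last inequality replaces the factorial by an exponential.

The underlying operator bound starts from an anticommutator of cubic operators. This device goes back to Bell \cite{bell}, and Christiansen \cite{chr} used it to get bounds in terms of the Hilbert--Schmidt norm. Hastings and O'Donnell \cite{ho} used related cubic operators for random quartic Hamiltonians. What we add is that the anticommutator stays in the unit ball of $\fl{\cdot}$, so the estimate closes up and holds for every tensor.

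The second part is a contraction argument of Kirkwood--Salsburg type \cite{ruelle}. It is close in spirit to Barvinok's zero-free regions for mixed discriminants \cite{barvinok}.

\subsection{Vector bundles}
The top Chern form of a Hermitian bundle, on a manifold whose dimension equals the rank, is exactly $\dett_4$ of the curvature. Griffiths \cite{grif} asked whether Chern forms of Griffiths positive bundles are weakly positive, i.e.\ positive on complex subspaces of the right dimension. This holds for $c_2$ \cite{grif}, for $c_3$ \cite{wan}, and under Nakano positivity \cite{finski}, which yields the positivity of $c_k$ under pinching with $\eps$ of order $1/k$. Du \cite{du} recently found counterexamples in every rank at least $9$, so some hypothesis is needed.

\begin{theorem}\label{th:bundle}
Let $(E,h)$ be a Hermitian holomorphic bundle with Chern curvature $\Theta$ on a complex manifold $M$. Let $1\le k\le\min(\operatorname{rk}E,\dim M)$ and $0\le\eps\le10^{-7}k^{-1/6}$. Suppose that for some Hermitian norm on $T^{1,0}_pM$,
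$$(1-\eps)|v|^2|w|^2\le\langle\Theta(v,\bar v)w,w\rangle\le|v|^2|w|^2\qquad(v\in T^{1,0}_pM,\ w\in E_p).$$
Then $c_k(E,h)$ is positive on every complex $k$-plane at $p$.
\end{theorem}

Section~\ref{sec:pre} collects facts about flattenings, exterior algebras and curvature tensors. Section~\ref{sec:op} proves the operator bounds and Theorem~\ref{th:size}. Section~\ref{sec:const} treats the constant term and completes the proof of the main theorem. Vector bundles are handled in Section~\ref{sec:bundle}.

\section{Preliminaries}\label{sec:pre}

\subsection{Tensors and flattenings}
The norm $\fl{\cdot}$ is unchanged by permuting the modes, by complex conjugation, by padding with zeros, and by a unitary change of basis in any mode. For $X\in(\mathbb{C}^n)^{\otimes4}$, a flattening with $n$ rows shows that $\sum|X_{ijkl}|^2\le n\fl{X}^2$.

\begin{lemma}\label{lem:inj}
If $X\in(\mathbb{C}^n)^{\otimes4}$ and $|X(x,y,z,w)|\le\nu$ for all unit vectors, then $\fl{X}\le n\nu$. For real $X$ it is enough to test real vectors.
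\end{lemma}
\begin{proof}
For a unit vector $x$ we have $\sum_{j,k}\|X(x,e_j,e_k,\cdot)\|^2\le n^2\nu^2$. This bounds the flattenings of type $1|3$. By the singular value decomposition, a matrix of Hilbert--Schmidt norm $1$ is a combination of products $x\otimes y$ of unit vectors, with nonnegative coefficients of sum at most $\sqrt n$. Applying this on both sides bounds the flattenings of type $2|2$.
\end{proof}

\begin{lemma}\label{lem:contr}
Let $\fl{X},\fl{Y}\le1$. Contracting two modes of $X$ with two modes of $Y$ gives a tensor $Z$ with $\fl{Z}\le1$. Contracting three modes gives a matrix of operator norm at most $1$.
\end{lemma}
\begin{proof}
Write $Z_{ijkl}=\sum_{p,q}X_{ijpq}Y_{klpq}$, and split $i,j,k,l$ into nonempty sets of inputs and outputs. After exchanging $X$ and $Y$ if necessary, one of $i,j$ is an input and one of $k,l$ is an output. Regard $p,q$ as outputs of $X$ and inputs of $Y$. The chosen flattening of $Z$ is then the composition of a flattening of $X$ and a flattening of $Y$, each tensored with an identity. In the second statement, the matrix is a product of two flattenings.
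\end{proof}

\subsection{Exterior algebra}
Let $\Lambda=\bigoplus_k\Lambda^k$ be the complex exterior algebra on $\theta_1,\ldots,\theta_d$. The monomials are orthonormal, and the inner product is antilinear in its first argument. We also write $\theta_i$ for left multiplication, and $\partial_i$ for its adjoint, so that $\partial_i\theta_j+\theta_j\partial_i=\delta_{ij}$. The operator $\sum\theta_i\partial_i$ acts on $\Lambda^k$ as the scalar $k$. Hence $\eta\mapsto(\partial_i\eta)_i$ has norm $\sqrt k$ on $\Lambda^k$, which gives
\begin{equation}\label{eq:basic}
\Big\|\sum_i\theta_i\eta_i\Big\|^2\le k\sum_i\|\eta_i\|^2\quad(\eta_i\in\Lambda^{k-1}),\qquad
\Big\|\sum_{i,j}B_{ij}\theta_i\partial_j\Big\|_{\Lambda^k}\le k\|B\|.
\end{equation}
A product is \textit{normally ordered} if every $\theta$ stands to the left of every $\partial$. Any product is a signed sum of normally ordered ones, with one term for each set of disjoint \textit{contractions}: a contraction replaces a $\partial_i$ and a $\theta_j$ to its right by $\delta_{ij}$ (Wick's rule).

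A \textit{quartic} is an element $H=\sum X_{ijkl}\theta_i\theta_j\theta_k\theta_l$. We put $\fl{H}:=\fl{X}$ for the unique totally antisymmetric choice of $X$. Antisymmetrization is an average of signed permutations of modes, so $\fl{H}\le\fl{X}$ for every other choice.

Suppose now that $d=2D$, and name the generators $\psi_1,\ldots,\psi_D,\phi_1,\ldots,\phi_D$. Put
$$\omega:=\sum_i\psi_i\phi_i,\qquad \Delta:=\sum_i\partial_{\phi_i}\partial_{\psi_i},\qquad \tr f:=\langle e^\omega,f\rangle.$$
Thus $\tr f$ is the sum of the coefficients of the monomials $\prod_{i\in I}\psi_i\phi_i$ in $f$. As $\Delta$ is the adjoint of multiplication by $\omega$, it is also the constant term of $e^\Delta f$. We call a quartic $H$ \textit{traceless} if $\Delta H=0$, and \textit{Hermitian} if
\begin{equation}\label{eq:herm}
H=\sum J_{ijkl}\,\psi_i\phi_k\psi_j\phi_l\qquad\text{with}\quad\overline{J_{ijkl}}=J_{klij}.
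\end{equation}
Such an $H$ is traceless if each contraction of one of $i,j$ with one of $k,l$ in $J$ vanishes. The antilinear automorphism $\psi_i\mapsto\phi_i$, $\phi_i\mapsto-\psi_i$ fixes $\omega$ and every Hermitian $H$, so all $\tr H^k$ are real.

\subsection{Curvature tensors}
The integrand is a relative invariant, like the hyperdeterminant. If $A^*R:=R(A\cdot,A\cdot,A\cdot,A\cdot)$, then \eqref{eq:gb} gives
\begin{equation}\label{eq:inv}
\GB(A^*R)=\det(A)^2\,\GB(R).
\end{equation}
Take $D=n$ and attach to $R$ the Hermitian quartic $\widehat R:=\frac14\sum R_{ijkl}\psi_i\phi_k\psi_j\phi_l$. For the sphere, $\widehat{R^0}=\omega^2/2$. Expanding the $m$th power, we get
\begin{equation}\label{eq:top}
\widehat R^{\,m}=2^{-m}n!\,\GB(R)\prod_{i=1}^n\psi_i\phi_i.
\end{equation}

\begin{lemma}\label{lem:berger}
If $|\sec|\le\kappa$, then $\fl{\widehat R}\le\kappa n/3$.
\end{lemma}
\begin{proof}
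Let $q(x,y)=R(x,y,x,y)$, so $|q(x,y)|\le\kappa|x|^2|y|^2$. By the Bianchi identity,
$$24R(x,y,z,w)=\sum_{s,t=\pm1}st\,\big(q(x+sz,y+tw)-q(x+sw,y+tz)\big).$$
For unit vectors, $\sum_s|x+sz|^2=4$, so the right side has modulus at most $32\kappa$. This is the classical bound $|R(x,y,z,w)|\le\frac43\kappa$. Now apply Lemma~\ref{lem:inj}.
\end{proof}

\section{Quartic operators}\label{sec:op}

Let $X\in(\mathbb{C}^d)^{\otimes4}$ and $p+q=4$. Denote by $X^{p,q}$ the operator $\sum X_{ijkl}b_ib_jb_kb_l$ in which the first $p$ letters $b$ stand for $\theta$ and the last $q$ for $\partial$. It changes the degree by $p-q$.

\begin{theorem}\label{th:op}
Let $\fl{X}\le1$ and $2\le\ell\le d$. As maps into $\Lambda^\ell$, the operators $X^{3,1}$, $X^{2,2}$ and $X^{1,3}$ have norm at most $8\ell$, and $X^{4,0}$ has norm at most $9\sqrt{\ell d}$.
\end{theorem}
\begin{proof}
Let $\alpha_k$ be the supremum of the norm of $Y^{2,2}$ on $\Lambda^k$ over all $Y$ with $\fl{Y}\le1$. It is finite, since $d$ is fixed.

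Let $p\ge2$. Write $X^{p,q}=\sum_i\theta_iT_i$, where $T_i$ is normally ordered, with $r=p-1$ factors $\theta$ and $3-r$ factors $\partial$. For a unit vector $\eta\in\Lambda^k$, the first inequality in \eqref{eq:basic} gives
\begin{equation}\label{eq:anti}
\|X^{p,q}\eta\|^2\le(k+p-q)\,\Big\langle\eta,\sum_i(T_i^*T_i+T_iT_i^*)\,\eta\Big\rangle.
\end{equation}
Bring $T_i^*T_i+T_iT_i^*$ to normal order. Since $T_i$ has odd length, the two terms without contractions cancel. The number of terms with $j\ge1$ contractions is
$$j!\binom rj^2+j!\binom{3-r}j^2.$$
For $j=1,2,3$ this equals $5,2,0$ if $p\in\{2,3\}$, and $9,18,6$ if $p=4$.

After summation over $i$, the coefficient tensor of such a term is a contraction of $X$ with $\overline X$ along $j+1$ modes. We use Lemma~\ref{lem:contr} to bound each term on $\Lambda^k$.
\begin{itemize}
\item For $j=1$, it is $\pm Z^{2,2}$ with $\fl{Z}\le1$, so its norm is at most $\alpha_k$.
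\item For $j=2$, it is $\pm\sum B_{ab}\theta_a\partial_b$ with $\|B\|\le1$, so its norm is at most $k$.
\item For $j=3$, it is a scalar of modulus at most $\sum|X_{ijkl}|^2\le d$.
\end{itemize}
Taking $p=2$ in \eqref{eq:anti} and passing to the supremum, we obtain the quadratic inequality
$$\alpha_k^2\le k(5\alpha_k+2k).$$
Therefore $\alpha_k\le6k$, which proves the claim for $X^{2,2}$.

For $p=3$, it follows that $X^{3,1}:\Lambda^k\to\Lambda^{k+2}$ has squared norm at most $32k(k+2)$. With $\ell=k+2$ this is at most $64\ell^2$. The map $X^{1,3}:\Lambda^{\ell+2}\to\Lambda^\ell$ is the adjoint of some $Y^{3,1}$ with $\fl{Y}\le1$, so its squared norm is at most $32\ell(\ell+2)\le64\ell^2$. Finally, for $p=4$ and $\ell=k+4$, the squared norm is at most $\ell(54k+18k+6d)\le78\ell d$.
\end{proof}

Multiplication by a quartic is an operator of type $(4,0)$. Hence every quartic $H$ satisfies
\begin{equation}\label{eq:power}
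\|H^k\|\le(9d\fl{H})^k.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:size}]
Take four disjoint groups of $n$ generators, so that $d=4n$, and let $H=\sum X_{ijkl}\theta^1_i\theta^2_j\theta^3_k\theta^4_l$. Then $\|H^n\|=n!\,|\dett_4(X)|$. By \eqref{eq:power} and $n!\ge(n/e)^n$, we get $|\dett_4(X)|\le(36e\fl{X})^n$, and $36e<100$.

For a curvature tensor take $d=2n$. By \eqref{eq:top}, \eqref{eq:power} and Lemma~\ref{lem:berger},
$$|\GB(R)|\le\frac{2^m(6\kappa n^2)^m}{n!}\le(12e^2\kappa)^m\le(90\kappa)^m.$$
The bounds on $\chi(M)$ follow from Theorem~\ref{th:chern} and from Bishop's inequality $\vol(M)\le\delta^{-m}v_n$, valid when $\Ric\ge(n-1)\delta>0$.
\end{proof}

\section{The constant term}\label{sec:const}

In this section $d=2D$, and the generators are paired as in Section~\ref{sec:pre}.

\begin{theorem}\label{th:const}
Let $H$ be a traceless quartic with $\fl{H}\le10^{-4}d^{-1/6}$. Then $\tr e^H\ne0$. If $H$ is also Hermitian, then $\tr e^H\ge1$.
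\end{theorem}
\begin{proof}
Write $H=\sum X_{ijkl}\theta_i\theta_j\theta_k\theta_l$ with $X$ totally antisymmetric, and put $\mu=\fl{X}$. Consider
$$\Psi:=e^\Delta e^H=\Psi_0+\Psi_2+\Psi_4+\cdots,\qquad\Psi_\ell\in\Lambda^\ell.$$
Its constant term is $\Psi_0=\tr e^H$. Since $e^\Delta$ is invertible, $\Psi\ne0$.

We first derive a linear equation for $\Psi$. We have $[\Delta,\psi_i]=\partial_{\phi_i}$ and $[\Delta,\phi_i]=-\partial_{\psi_i}$. Thus
$$e^\Delta\theta_ie^{-\Delta}=\theta_i+\widetilde\partial_i,\qquad\widetilde\partial_i=\sum_j\Omega_{ij}\partial_j,$$
where $\Omega$ is an antisymmetric signed permutation matrix. The condition $\Delta H=0$ says that $\sum_{i,j}\Omega_{ij}X_{ijkl}=0$. So when $\theta+\widetilde\partial$ is substituted into $H$ or into one of its derivatives, all the terms with contractions vanish, and we may reorder the factors as if they anticommuted.

The operator $\partial_i$ commutes with $\Delta$, and
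$$\partial_ie^H=4\sum_{j,k,l}X_{ijkl}\theta_j\theta_k\theta_l\,e^H.$$
Apply $e^\Delta$, multiply by $\theta_i$, and sum over $i$. In degree $\ell\ge2$ this gives
\begin{equation}\label{eq:ks}
\ell\,\Psi_\ell=4\big(X^{4,0}\Psi_{\ell-4}+3X_1^{3,1}\Psi_{\ell-2}+3X_2^{2,2}\Psi_\ell+X_3^{1,3}\Psi_{\ell+2}\big).
\end{equation}
Here $X_q$ is obtained by applying $\Omega$ to the last $q$ modes of $X$, so $\fl{X_q}=\mu$. The constant term enters the right side only for $\ell=4$, where it contributes $4\Psi_0H$.

Next we show that \eqref{eq:ks} is a contraction on the positive degrees. Put $\lambda=d^{-1/6}$, and for an even element $f$ let
$$|f|_\lambda:=\max_{\ell\ge2}\lambda^{\ell/2}\|f_\ell\|.$$
Divide \eqref{eq:ks} by $\ell$ and apply Theorem~\ref{th:op}, using $9\sqrt{\ell d}\le9\ell\sqrt d$. We find
$$
|\Psi-\Psi_0H|_\lambda\le\mu\big(36\sqrt d\,\lambda^2+96\lambda+96+32\lambda^{-1}\big)|\Psi|_\lambda\le260\,\mu d^{1/6}|\Psi|_\lambda\le\tfrac14|\Psi|_\lambda.
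$$
If $\Psi_0=0$, this forces $\Psi=0$, a contradiction. Hence $\tr e^H\ne0$. The triangle inequality also gives $|\Psi-\Psi_0H|_\lambda\le\frac13|\Psi_0H|_\lambda$, and in degree $4$ this implies
\begin{equation}\label{eq:four}
\|\Psi_4-\Psi_0H\|\le\tfrac13|\Psi_0|\,\|H\|.
\end{equation}

Now let $H$ be Hermitian. The number $\tr(He^H)$ is the constant term of $H(\theta+\widetilde\partial)\Psi$, which is $H(\widetilde\partial)\Psi_4$. By \eqref{eq:herm}, the operator
$$H(\widetilde\partial)=\sum J_{ijkl}\,\partial_{\phi_i}\partial_{\psi_k}\partial_{\phi_j}\partial_{\psi_l}$$
is the adjoint of multiplication by $H$. So $\tr(He^H)=\langle H,\Psi_4\rangle$. Both traces are real, and \eqref{eq:four} yields
$$\frac{\tr(He^H)}{\tr e^H}\ge\tfrac23\|H\|^2\ge0.$$
All of this applies to $tH$ for $0\le t\le1$. Therefore the real polynomial $F(t)=\tr e^{tH}$ has no zero on $[0,1]$ and satisfies $tF'(t)/F(t)\ge0$ there. As $F(0)=1$, we conclude that $F(1)\ge1$.
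\end{proof}

The integrand will be an average of such constant terms over the scale of $H$. The next proposition controls the scales to which Theorem~\ref{th:const} does not apply.

\begin{proposition}\label{prop:avg}
Let $s\ge\max(2,\frac d4+\frac12)$, and let $H$ be a traceless Hermitian quartic with $\fl{H}\le10^{-6}s\,d^{-1/6}$. Then
$$P_s(H):=\sum_{0\le k\le d/4}\frac{\tr H^k}{k!\,(s-1)(s-2)\cdots(s-k)}\ge\frac12.$$
\end{proposition}
\begin{proof}
Let $u$ be a random variable with density $u^{s-1}e^{-u}/\Gamma(s)$ on $(0,\infty)$. For $k<s$ we have $\mathbb{E}u^{-k}=1/((s-1)\cdots(s-k))$. Since $H^k=0$ for $4k>d$,
$$P_s(H)=\mathbb{E}\,\tr e^{H/u}.$$
Put $u_0=s/100$. For $u\ge u_0$, Theorem~\ref{th:const} gives $\tr e^{H/u}\ge1$. For $u<u_0$ we separate the term $k=0$, which equals $1$. Thus
$$P_s(H)\ge1-\sum_{1\le k\le d/4}\frac{|\tr H^k|}{k!}\,\mathbb{E}\big[u^{-k};\,u<u_0\big].$$
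Let $\mu=\fl{H}$. Since $\|e^\omega\|=2^{d/4}\le2^s$, inequality \eqref{eq:power} gives $|\tr H^k|\le2^s(9d\mu)^k$. Since $s-k\ge\frac12$ and $\Gamma(s+1)\ge(s/e)^s$,
$$\mathbb{E}\big[u^{-k};\,u<u_0\big]\le\frac{2u_0^{s-k}}{\Gamma(s)}\le2s\Big(\frac e{100}\Big)^su_0^{-k}.$$
Finally, $9d\mu/u_0\le3600\mu\le0.0036s$. So the sum is at most
$$2s\Big(\frac{2e}{100}\Big)^se^{0.0036s}\le2s\,(0.055)^s<\frac12.\qedhere$$
\end{proof}

It remains to make the perturbation traceless. We do this by a change of basis, in the manner of operator scaling \cite{gurvits}. Such a scaling was also used for Chern forms in \cite{wan}.

\begin{lemma}[Normal form]\label{lem:einstein}
Let $n=2m\ge4$ and $\eps\le\frac1{100}$, and suppose that the sectional curvatures of $R$ lie in $[1-\eps,1]$. There is $A\in\mathrm{GL}(n,\mathbb{R})$ with $\det(A)^2\le(1+5\eps)^m$ such that $W:=A^*R-R^0$ has zero Ricci tensor and sectional curvatures in $[-5\eps,5\eps]$.
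\end{lemma}
\begin{proof}
Consider $f(S)=\sum R_{ijkl}S_{ik}S_{jl}$ on positive definite matrices $S$ of determinant $1$. Let $s_1\ge\cdots\ge s_n$ be the eigenvalues of $S$, and let $K_{ij}$ be the sectional curvatures of the coordinate planes in an orthonormal eigenbasis. Then $f(S)=\sum_{i\ne j}s_is_jK_{ij}\ge(1-\eps)s_1s_2$. Since $1\le s_1s_2^{n-1}=(s_1s_2)^{n-1}s_1^{2-n}$, the sublevel sets of $f$ are compact.

Let $S$ be a minimizer. Then $\sum_{j,l}R_{ijkl}S_{jl}=\beta(S^{-1})_{ik}$ for some $\beta>0$. In particular, $\beta=s_i\sum_{j\ne i}s_jK_{ij}$ for every $i$. Compare $i=1$ with $i=n$, and put $\sigma=s_2+\cdots+s_{n-1}\ge2s_n$. We get
$$(1-\eps)s_1(s_n+\sigma)\le s_n(s_1+\sigma),\quad\text{that is,}\quad\sigma\big((1-\eps)s_1-s_n\big)\le\eps s_1s_n.$$
It follows that $(1-\frac32\eps)s_1\le s_n$.

Rescale $S$ so that $\beta=n-1$, and take $A=S^{1/2}$. The Ricci tensor of $A^*R$ is then $(n-1)I$, so that of $W$ is zero. The sectional curvatures of $A^*R$ lie in the interval $[(1-\eps)s_n^2,s_1^2]$. This interval contains $1$, which is an average of sectional curvatures. The ratio of its endpoints is at most $(1-\eps)^{-1}(1-\frac32\eps)^{-2}\le1+5\eps$. This gives the bound on $W$, as well as $\det(A)^2\le s_1^n\le(1+5\eps)^m$.
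\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $A$ and $W$ from Lemma~\ref{lem:einstein}, and let $d=2n$. The quartic of $A^*R$ is $\omega^2/2+\widehat W$. Since
$$\omega^{n-2k}\widehat W^k=(n-2k)!\,\tr\widehat W^k\prod_i\psi_i\phi_i,$$
the binomial theorem and \eqref{eq:top} give
$$
\GB(A^*R)=\sum_{k=0}^m\binom mk\frac{2^k(n-2k)!}{n!}\tr\widehat W^k=\sum_{k=0}^m\frac{\tr\widehat W^k}{k!\,(n-1)(n-3)\cdots(n-2k+1)}.
$$
This is $P_s(H)$ for $H=\widehat W/2$ and $s=(n+1)/2=\frac d4+\frac12$. The quartic $H$ is Hermitian, and it is traceless because $W$ has zero Ricci tensor. By Lemma~\ref{lem:berger},
$$\fl{H}\le\tfrac56\eps n\le10^{-7}n^{5/6}\le10^{-6}s\,d^{-1/6}.$$
Proposition~\ref{prop:avg} gives $\GB(A^*R)\ge\frac12$. Together with \eqref{eq:inv}, this proves (i).

For (ii), apply (i) at each point to $-R/\kappa$. Since $\GB$ is homogeneous of degree $m$, we obtain $(-1)^m\GB(R)\ge\frac12(1+5\eps)^{-m}\kappa^m$. Now integrate and use Theorem~\ref{th:chern}.
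\end{proof}

\begin{remark}
The exponent $1/6$ comes from the choice of $\lambda$ in the proof of Theorem~\ref{th:const}. The weight has to damp the term $X^{4,0}$, of relative size $\mu\sqrt d$, without amplifying $X_3^{1,3}$ too much. The other bounds in Theorem~\ref{th:op} do not involve $d$. If Theorem~\ref{th:const} held with $d^{-1/6}$ replaced by a small absolute constant, the rest of the proof would give the Hopf conjecture under a pinching independent of the dimension. We do not know whether this stronger statement is true.
\end{remark}

\section{Bundle tensors}\label{sec:bundle}

Let $R\in(\mathbb{C}^k)^{\otimes4}$ satisfy $\overline{R_{abcd}}=R_{badc}$, and write $R[v,w]:=\sum R_{abcd}v_a\bar v_bw_c\bar w_d$.

\begin{theorem}\label{th:hyper}
Let $0\le\eps\le10^{-7}k^{-1/6}$. If $1-\eps\le R[v,w]\le1$ for all unit vectors $v,w$, then $\dett_4(R)>0$.
\end{theorem}
\begin{proof}
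We again start with a normal form. On pairs of positive definite Hermitian matrices of determinant $1$, the function $\sum R_{abcd}S_{ab}T_{cd}$ is at least $(1-\eps)\tr S\tr T$, so it attains a minimum. At a minimizer, the Hermitian matrix $\sum_{c,d}R_{abcd}T_{cd}$ is proportional to the transpose of $S^{-1}$. Its eigenvalues lie between $(1-\eps)\tr T$ and $\tr T$. Hence $S$ has condition number at most $(1-\eps)^{-1}$, and the same holds for $T$.

Define $R'$ by $R'[v,w]=\gamma R[S^{1/2}v,T^{1/2}w]$. For a suitable $\gamma>0$, the tensor $Y_{abcd}:=R'_{abcd}-\delta_{ab}\delta_{cd}$ satisfies
$$\sum_aY_{aacd}=0,\qquad\sum_cY_{abcc}=0.$$
By relative invariance, $\dett_4(R')=\gamma^k\dett_4(R)$. On unit vectors, $R'[v,w]$ has mean $1$ and varies by a factor of at most $(1-\eps)^{-3}\le1+\frac72\eps$. Thus $|Y[v,w]|\le\frac72\eps$. The norm of a Hermitian form equals its numerical radius, and that of any sesquilinear form is at most twice its numerical radius. So the multilinear form $Y$ is bounded by $7\eps$ on unit vectors, and $\fl{Y}\le7\eps k$ by Lemma~\ref{lem:inj}.

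Take $D=2k$, so that there are $4k$ generators, and put
$$H=\sum Y_{abcd}\,\psi_a\phi_b\psi_{k+c}\phi_{k+d},\qquad\omega_1=\sum_{i\le k}\psi_i\phi_i,\qquad\omega_2=\omega-\omega_1.$$
The quartic $H$ is Hermitian and traceless. In $(\omega_1\omega_2+H)^k$, the coefficient of $\prod_i\psi_i\phi_i$ is $k!\,\dett_4(R')$. In $(\omega_1\omega_2)^{k-j}H^j$ it is $(k-j)!^2\tr H^j$. Therefore
$$\frac{\dett_4(R')}{k!}=\sum_{j=0}^k\frac{\tr H^j}{j!\,k(k-1)\cdots(k-j+1)}=P_{k+1}(H).$$
Since $\fl{H}\le7\cdot10^{-7}k^{5/6}\le10^{-6}(k+1)(4k)^{-1/6}$, Proposition~\ref{prop:avg} shows that this is at least $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bundle}]
Fix a complex $k$-plane at $p$, with orthonormal coordinates $z_a$, and a unitary frame of $E_p$. The form $c_k(E,h)$ is the sum of the principal $k\times k$ minors of $\frac{\sqrt{-1}}{2\pi}\Theta$. On the chosen plane, each minor equals
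$$(2\pi)^{-k}\,\dett_4(R)\prod_a\sqrt{-1}\,dz_a\wedge d\bar z_a,$$
where $R$ is the restriction of the curvature tensor to the plane and to the corresponding $k$ frame vectors. Each such $R$ satisfies the hypothesis of Theorem~\ref{th:hyper}, so every minor is positive.
\end{proof}

\begin{thebibliography}{99}
\bibitem{amanov}
Amanov, A. (2026). Group and algebra hyperdeterminant. \textit{arXiv preprint} arXiv:2603.14378.

\bibitem{bb}
Ballmann, W., Br\"uning, J. (2001). On the spectral theory of manifolds with cusps. \textit{Journal de Math\'ematiques Pures et Appliqu\'ees}, \textbf{80}, 593--625.

\bibitem{barvinok}
Barvinok, A. (2020). Stability and complexity of mixed discriminants. \textit{Mathematics of Computation}, \textbf{89}, 717--735.

\bibitem{bell}
Bell, J. S. (1962). On a conjecture of C. N. Yang. \textit{Physics Letters}, \textbf{2}, 116.

\bibitem{berger}
Berger, M. (1962). On the characteristic of positively-pinched Riemannian manifolds. \textit{Proceedings of the National Academy of Sciences}, \textbf{48}, 1915--1917.

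\bibitem{bk}
Bourguignon, J.-P., Karcher, H. (1978). Curvature operators: pinching estimates and geometric examples. \textit{Annales Scientifiques de l'\'Ecole Normale Sup\'erieure}, \textbf{11}, 71--92.

\bibitem{cay}
Cayley, A. (1843). On the theory of determinants. \textit{Transactions of the Cambridge Philosophical Society}, \textbf{8}, 1--16.

\bibitem{chern44}
Chern, S.-S. (1944). A simple intrinsic proof of the Gauss--Bonnet formula for closed Riemannian manifolds. \textit{Annals of Mathematics}, \textbf{45}, 747--752.

\bibitem{chern55}
Chern, S.-S. (1955). On curvature and characteristic classes of a Riemann manifold. \textit{Abhandlungen aus dem Mathematischen Seminar der Universit\"at Hamburg}, \textbf{20}, 117--126.

\bibitem{chr}
Christiansen, M. R. (2024). Hilbert--Schmidt estimates for fermionic 2-body reduced density matrices. \textit{Communications in Mathematical Physics}, \textbf{405}, 18.

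\bibitem{dx}
Donnelly, H., Xavier, F. (1984). On the differential form spectrum of negatively curved Riemannian manifolds. \textit{American Journal of Mathematics}, \textbf{106}, 169--185.

\bibitem{du}
Du, Y.-H. (2026). Griffiths positivity does not imply positivity of the top Chern form. \textit{arXiv preprint} arXiv:2610.05931.

\bibitem{finski}
Finski, S. (2020). On characteristic forms of positive vector bundles, mixed discriminants and pushforward identities. \textit{arXiv preprint} arXiv:2009.13107.

\bibitem{geroch}
Geroch, R. (1976). Positive sectional curvatures does not imply positive Gauss--Bonnet integrand. \textit{Proceedings of the American Mathematical Society}, \textbf{54}, 267--270.

\bibitem{grif}
Griffiths, P. A. (1969). Hermitian differential geometry, Chern classes, and positive vector bundles. In \textit{Global Analysis} (pp.~185--251). University of Tokyo Press.

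\bibitem{gromov}
Gromov, M. (1991). K\"ahler hyperbolicity and $L_2$-Hodge theory. \textit{Journal of Differential Geometry}, \textbf{33}, 263--292.

\bibitem{gt}
Gromov, M., Thurston, W. (1987). Pinching constants for hyperbolic manifolds. \textit{Inventiones Mathematicae}, \textbf{89}, 1--12.

\bibitem{gurvits}
Gurvits, L. (2004). Classical complexity and quantum entanglement. \textit{Journal of Computer and System Sciences}, \textbf{69}, 448--484.

\bibitem{ho}
Hastings, M. B., O'Donnell, R. (2022). Optimizing strongly interacting fermionic Hamiltonians. In \textit{Proceedings of the 54th Annual ACM Symposium on Theory of Computing} (pp.~776--789).

\bibitem{jx}
Jost, J., Xin, Y. L. (2000). Vanishing theorems for $L^2$-cohomology groups. \textit{Journal f\"ur die reine und angewandte Mathematik}, \textbf{525}, 95--112.

\bibitem{klembeck}
Klembeck, P. F. (1976). On Geroch's counterexample to the algebraic Hopf conjecture. \textit{Proceedings of the American Mathematical Society}, \textbf{59}, 334--336.

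\bibitem{kulkarni}
Kulkarni, R. S. (1972). On the Bianchi identities. \textit{Mathematische Annalen}, \textbf{199}, 175--204.

\bibitem{luck}
L\"uck, W. (2002). \textit{$L^2$-invariants: theory and applications to geometry and $K$-theory}. Springer.

\bibitem{ruelle}
Ruelle, D. (1969). \textit{Statistical mechanics: rigorous results}. Benjamin.

\bibitem{wan}
Wan, X. (2026). Positivity of the third Chern form for Griffiths positive vector bundles. \textit{arXiv preprint} arXiv:2601.10424.
\end{thebibliography}
\end{document}
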